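\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\F{\mathbb F}\def\P{\mathbb P}
\def\A{\mathcal A}\def\cH{\mathcal H}\def\cM{\mathcal M}\def\cK{\mathcal K}
\def\fw{\mathfrak w}\def\fq{\mathfrak q}\def\fm{\mathfrak m}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{nul}

\title{The $p$-rank of Complete Subvarieties of Maximal Dimension in $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

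\begin{document}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field and $\A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $k$. By a theorem of van der Geer \cite{vdG}, a complete subvariety of $\A_g$ has codimension at least $g$, that is, dimension at most
$$d=g(g-1)/2 .$$
Over the complex numbers this bound is not attained.

\medskip\noindent
{\bf Theorem.} (Keel--Sadun) For $g\ge3$, $\A_g\otimes\C$ has no complete subvariety of codimension $g$. \cite[Cor.~1.2]{KS}

\medskip
The exact maximal dimension over $\C$ was found by Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}. Both proofs are transcendental, and the theorem is false in characteristic $p>0$. Oort \cite{O1} showed that the locus $V_0$ of $p$-rank $0$ is complete. It has codimension $g$, and it is irreducible for $g\ge3$ \cite{EvG}. Following a remark of Oort, Keel and Sadun asked whether $V_0$ is the only complete subvariety of codimension $g$ \cite[Question~7.2]{KS}. Thus one has to exclude the generic $p$-ranks $1,\dots,g$. I know of no earlier result in the literature which excludes any of them. In this paper we exclude all but one.

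\medskip\noindent
{\bf Theorem 1.} Let $p$ be odd and $g\ge3$. Let $X\subset\A_g$ be a complete irreducible subvariety of codimension $g$ in characteristic $p$, and let $f$ be the $p$-rank of its generic point.
\begin{itemize}
\item[(a)] If $f\le g-3$, then $X=V_0$.
\item[(b)] $f$ is neither $g-1$ nor $g$.
\end{itemize}

This falls short of a full answer to the question: the value $f=g-2$ and the prime $2$ are not decided here.

The proof runs as follows. The top Chern class of the Hodge bundle vanishes for every abelian scheme, principally polarized or not. We apply this to the quotient of the family on $X$ by a subgroup of order $p$, and to the dual of the quotient. Because $X$ has the largest possible dimension, the resulting relations determine many intersection numbers. If $f\le g-3$, they show that pulling back by a partial Frobenius morphism does not raise the degree of a variety attached to $X$. That variety is then periodic, and for $f>0$ this contradicts a theorem of D'Addezio. If $f\ge g-1$, the relations and the Hodge index theorem show that an effective class attached to a subgroup of order $p$ is either zero or large. We show that such classes vanish, and deduce that the family has a constant elliptic factor, which is impossible.

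Several ingredients come from earlier work. That a generically injective Frobenius map makes the Hodge bundle semi-positive is the mechanism of \cite{Ja} and \cite{Ro}; we use its rank one case. The descent argument at the end of Section 3.3 follows the method of R\"ossler \cite{Ro} and Yuan \cite{Yu}. The rank computation in Section 3.4 is a numerical counterpart of the linear algebra in \cite[\S4]{KS}.

Section 2 contains the definitions and the computations of intersection numbers. The theorem is proved in Section 3.

\section{Definitions and Intersection Numbers}
A counterexample to Theorem 1 can be spread out and specialized, so we take $k=\overline{\F}_p$. We add a level structure prime to $p$ to make $\A_g$ a scheme. Throughout, $p$ is odd, $g\ge3$ and $n=g-1$.

\begin{defn}
A \emph{family} is an abelian scheme $B$ over a smooth projective connected variety $S$. Its Hodge bundle is $E_B=(\Lie B)^\vee$, and $\lambda(B)=c_1(E_B)$.
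\end{defn}

We replace $S$ by alterations freely, dividing intersection numbers by the degree of the alteration. After an alteration, any finite subgroup scheme of the geometric generic fiber extends to a finite flat subgroup, and any subspace of the geometric generic fiber of a vector bundle extends to a subbundle. So every abelian variety isogenous to the geometric generic fiber of $B$ defines a family.

Classes are taken up to numerical equivalence. We write $D\le D'$ if $D'-D$ is the class of an effective $\Q$-divisor on some alteration. This order is preserved by intersecting with $\dim S-1$ nef classes. The class $\lambda(B)$ is nef. For polarized $B$, $\lambda(B)^{\dim S}>0$ if and only if the moduli map is generically finite. These facts follow from \cite[V.2.5]{FC} and Zarhin's trick.

\begin{prop}\label{vdg}
(van der Geer) For a family $B$ of relative dimension $g$, $c_g(E_B)=0$. If $B$ is principally polarized, $c(E_B)c(E_B^\vee)=1$. \cite{vdG}
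\end{prop}

No polarization is needed for the first assertion. For $l$ prime to $p$, the class of $B[l]$ is $l^{2g}$ times that of the zero section, and the zero section is open and closed in $B[l]$. So its self-intersection vanishes.

Put $P(t)=t^n+\lambda_1t^{n-1}+\dots+\lambda_n$, and let $R$ be the quotient of $\Q[\lambda_1,\dots,\lambda_n]$ by the identity $P(t)P(-t)=(-1)^nt^{2n}$. This is the cohomology ring of the Lagrangian Grassmannian of dimension $d$. In it $\lambda_1^d\neq0$, and $\lambda_i\lambda_1^{d-i}$ is a positive multiple of $\lambda_1^d$ for $i\le n$.

\begin{defn}
A finite flat group $H$ of order $p$ over $S$ is given by a line bundle $\omega$ with maps $\omega^p\to\omega$ and $\omega\to\omega^p$, the first being the co-Lie complex of $H$ \cite{TO}. We put $z(H)=c_1(\omega)$.
\end{defn}

The Cartier dual of $H$ has class $-z(H)$. If $H$ has height one, $z(H)=-c_1(\Lie H)$.

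\begin{lem}\label{isog}
Let $H\subset B$ be a finite flat subgroup of $p$-power order.
\begin{itemize}
\item[(a)] If $H$ has order $p$ and $z=z(H)$, then
$$c(E_{B/H})=c(E_B)\frac{1+pz}{1+z},\qquad c(E_{(B/H)^t})=c(E_{B^t})\frac{1-z}{1-pz}.$$
So $\lambda(B/H)=\lambda(B)+(p-1)z$, and the relation $c(E_B)c(E_{B^t}^\vee)=1$ is preserved by $p$-power isogenies.
\item[(b)] If $H'\subset B'$ and $H\to H'$ is generically an isomorphism, then $\lambda(B'/H')-\lambda(B')\le\lambda(B/H)-\lambda(B)$.
\item[(c)] If $H$ has order $p$ and is generically multiplicative, then $z(H)\ge0$. If moreover $z(H)=0$, then $H$ is multiplicative everywhere.
\end{itemize}
\end{lem}
\begin{proof}
The co-Lie complex of $H$ is also $E_{B/H}\to E_B$. This and the same fact for the dual isogeny give (a). For (b), filter $H$ and $H'$ compatibly to reduce to order $p$; then there is a nonzero map $\omega'\to\omega$. In (c), the map $\omega\to\omega^p$ is invertible exactly where $H$ is multiplicative.
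\end{proof}

\begin{defn}
A family $B$ of relative dimension $g$ is \emph{balanced} if $c(E_B)=c(E_{B^t})$ and $c(E_B)c(E_B^\vee)=1$. We then write $\lambda_i=c_i(E_B)$ and $\lambda=\lambda_1$. We put $\kappa=(p-1)/2p$.
\end{defn}

\begin{lem}\label{unique}
Let $B$ be balanced, $H\subset B$ be of order $p$, and $z=z(H)$. Then $zP(-z)=zP(pz)=0$. If $\dim S=d+1$, then $z\lambda^d=0$. If $\dim S=d$, the following hold.
\begin{itemize}
\item[(a)] If $z\lambda^{d-1}=0$, then $z\phi=0$ for every polynomial $\phi$ of degree $d-1$ in $z,\lambda_1,\dots,\lambda_n$.
\item[(b)] $z^2\lambda^{d-2}=\kappa\, z\lambda^{d-1}$, and $z^3\lambda^{d-3}=\kappa' z\lambda^{d-1}$ for a constant $\kappa'\ne\kappa^2$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{isog}(a), $c_g(E_{B/H})=(p-1)zP(-z)$ and $c_g(E_{(B/H)^t})=(p-1)zP(pz)$. Both vanish by Proposition \ref{vdg}.

Let $C=R[z]/(P(-z))$. Writing $P(t)=(t+z)P_1(t)$, we see that $C$ is generated by $z$ and the $n-1$ coefficients of $P_1$, with relations $\rho_1,\dots,\rho_n$. Here $\rho_i$ is the coefficient of $t^{2n-2i}$ in $P(t)P(-t)$. So $C$ is an Artinian complete intersection, of socle degree $d+n-1$. By duality, the functional $\phi\mapsto\int_Sz\phi$ is the pairing with an element $y\in C$ such that $yP(pz)=0$. The degree of $y$ is $n$ if $\dim S=d$, and $n-1$ if $\dim S=d+1$.

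Omit $\rho_n$ to get a Cohen--Macaulay ring $C'$ of dimension one. At a nonzero complex point of $C'$ we have $P(t)P(-t)=\pm(t^{2n}-z^{2n})$ and $z\ne0$, hence $P(pz)\ne0$. So $P(pz)$ is a nonzerodivisor in $C'$. Now $yP(pz)$ is a multiple of $\rho_n$ in $C'$, and $\deg\rho_n=2n$. Hence $y=0$ if $\deg y=n-1$, and $y$ is unique up to a scalar if $\deg y=n$.

Since $z^{2n}=0$ in $C$, one solution is $y=P(-pz)$. The push-forward $C\to R$ sends $z^{n-1+i}$ to $\lambda_i$. So, up to the factor $(-p)^n$, it sends $z^iy$ to the coefficient of $u^{i+1}$ in $c(u)c(-u/p)$, where $c(u)=\sum\lambda_iu^i$. For $i=0,1,2$ these coefficients are
$$2\kappa\lambda,\qquad 2\kappa^2\lambda^2,\qquad 2\kappa^3\lambda^3-\theta/2p^3,$$
where $\theta=(p-1)(p^2+1)\lambda_1\lambda_2-2(p^3-1)\lambda_3$. The ring $R$ is the tautological ring of a toroidal compactification of $\A_n$, and $\theta$ is the class of the locus of $a$-number $\ge2$ \cite{vdG,EvG}. So $\theta\lambda^{d-3}\ne0$ in $R$. This proves (a) and (b).
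\end{proof}

\begin{cor}\label{gap}
In Lemma \ref{unique}, assume $\dim S=d$, $\lambda^d>0$ and $z\ge0$. Then either $z=0$ or $z\lambda^{d-1}\ge\kappa\lambda^d$.
\end{cor}
\begin{proof}
The Hodge index theorem gives $(z\lambda^{d-1})^2\ge\kappa(z\lambda^{d-1})\lambda^d$. If $z\lambda^{d-1}=0$, an effective divisor representing $z$ is exceptional for the moduli map. It is nef on the fibers of that map, since $\lambda+(p-1)z$ is nef. By the negativity lemma it is zero.
\end{proof}

Now let $A$ be a principally polarized family. The $a$-number of a fiber is the dimension of the kernel of the $p$-th power map on $\Lie A=H^1(\mathcal O_A)$. A line subbundle $\fw\subset\Lie A$ killed by this map is the Lie algebra of a subgroup of order $p$, whose class is $w=-c_1(\fw)$.

\begin{cor}\label{anumber}
Suppose the moduli map of $A$ is generically finite, and let $a$ be the generic $a$-number. If $a\ge2$, then $\dim S\le d-1$. If $a\ge3$, then $\dim S\le d-a$.
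\end{cor}
\begin{proof}
Otherwise we cut $S$ down to dimension $d$, respectively $d-a+1$. Take a subbundle of $\Lie A$ of rank $2$, respectively $a$, killed by the $p$-th power map, and apply Lemma \ref{unique} to the tautological line on its projectivization. In the first case $w\lambda^d>0$. In the second case $w\lambda^{d-1}=0$ and $w^{a-1}\lambda^{d-a+1}>0$. Both are impossible.
\end{proof}

The Frobenius map embeds $F^*\Lie A$ in $H^1_{dR}(A)$ as a Lagrangian subbundle. If a subbundle $\fq\subset\Lie A$ is killed by the $p$-th power map, $F^*\fq$ becomes a subbundle of $E_A$. So we get a form
$$\beta(u,v)=\langle Fu,v\rangle$$
on $\fq$, which is $p$-linear in $u$ and linear in $v$ (compare \cite[\S7]{KS}). On the whole kernel of the $p$-th power map at a point, the right kernel of $\beta$ is the intersection with the image of that map. The left kernel consists of the $u$ with $Fu\in V(E_A)$.

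For a line $\fw$ as above, the $p$-th power map induces $F^*(\Lie A/\fw)\to(E_A/F^*\fw)^\vee$. Its determinant is a section of a line bundle of class
\begin{equation}\label{delta}
\Delta=(p-1)\lambda-2pw=2p(\kappa\lambda-w),
\end{equation}
and it vanishes exactly where $a\ge2$.

\begin{defn}
Let $\fw\subset\fq\subset\Lie A$ be subbundles of ranks $1$ and $2$ killed by the $p$-th power map. The flag is \emph{of type $L$} if $\beta(\fw,\fq)=0$, and \emph{of type $R$} if $\beta(\fq,\fw)=0$.
\end{defn}

\begin{lem}\label{LR}
Let $g\ge4$ and $\dim S=d-1$. For flags of a given type, the vector of intersection numbers $(w^i\lambda^{d-1-i})_i$ lies in a line depending only on $g$, $p$ and the type.
\end{lem}
\begin{proof}
Put $x=-c_1(\fq/\fw)$ and $\chi(t)=\sum\lambda_it^{g-i}$. The bundle $E_A$ has the quotient $\fq^\vee$ and the subbundle $F^*\fq$. So for a monic polynomial $e(t)$ of degree $g-3$ we have $xG=0$, where
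$$\begin{array}{lll}
L:&\chi(t)=(t+w)(t-pw)(t+x)e(t),&G=(px+w)e(px),\\
R:&\chi(t)=(t+w)(t-pw)(t-px)e(t),&G=(x+pw)e(-x).
\end{array}$$
Also $x\gamma=0$ for $\gamma=w^2e(0)$, since $\lambda_g=0$. Write $(-1)^g\chi(t)\chi(-t)=\Phi(t^2)$ with $\Phi(T)=T^g+\rho_1T^{g-1}+\dots+\rho_g$. All $\rho_i$ vanish on $S$.

We work in the polynomial ring $\mathcal P$ over $\C$ on $w$, $x$ and the $g-3$ coefficients of $e$. Put
$$C'=\mathcal P/(\rho_1,\dots,\rho_{g-2}),\qquad C''=\mathcal P/(\rho_1,\dots,\rho_{g-3},G).$$
We use an elementary fact. If $T^r+aT+b$, with $r\ge2$, has roots $s\neq0$ and $p^2s$, then
$$a=-s^{r-1}(1+p^2+\dots+p^{2r-2}),\qquad b=s^r(p^2+\dots+p^{2r-2}).$$
So $b\ne0$, $s$ is determined by $a$ and $b$, and both roots are simple.

At a nonzero point of $C'$ we have $\Phi=T^g+aT+b$. Here $w\ne0$, since otherwise $0$ is a double root. The fact, with $s=w^2$, gives $\rho_{g-1}\ne0$ and $x\ne0$. If $G=0$, then $x^2$ and $p^2x^2$ are roots. So $x^2=w^2$, and $w^2$ or $p^2w^2$ is a double root, which is impossible. Hence $C'$ and $C''$ are complete intersections of dimension one. The elements $\rho_{g-1},x,G$ are nonzerodivisors in $C'$, and $\rho_{g-2}$ is a nonzerodivisor in $C''$.

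Next, $\gamma$ is a nonzerodivisor in $C''$. At a point of $C''$, both $x^2$ and $p^2x^2$ are roots of $\Phi$. If $w=0$, then $\Phi=T^2(T^{g-2}+\rho_{g-2})$. This forces $x=0$, so $0$ is a triple root and the point is the origin. If $w\ne0$ and $e(0)=0$, the argument of the previous paragraph applied to $\Phi/T$ gives a contradiction.

The ring $C'/(\rho_{g-1})$ is an Artinian complete intersection of socle degree $(d-1)+(2g-4)$. So integration over $S$ is the pairing with some $y\in C'$ of degree $2g-4$, and in $C'$
$$yxG=u\rho_{g-1},\qquad yx\gamma=u'\rho_{g-1},\qquad\deg u=g-3 .$$
It follows that $u\gamma=u'G$ in $C'$. Hence $u\gamma=c\rho_{g-2}$ in $C''$, where $c$ is a constant because both $u\gamma$ and $\rho_{g-2}$ have degree $2g-4$. The rings $C'$ and $C''$ agree in degree $g-3$. So the linear maps $y\mapsto u\mapsto c$ are injective, and $y$ is unique up to a scalar.
\end{proof}

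We also need the following results on $F$-isocrystals.

\begin{prop}\label{crys}
(de Jong, Kedlaya, D'Addezio) Let $A$ be an abelian scheme with constant Newton polygon over a smooth connected variety $U$ over a finite field, and let $\cM$ be its contravariant Dieudonn\'e $F$-isocrystal.
\begin{itemize}
\item[(a)] The algebras $\End(A)\otimes\Q_p$, $\End(A[p^\infty])\otimes\Q$ and $\End(\cM)^{op}$ coincide, and they do not change on passing to the generic point. \cite{dJ}
\item[(b)] A subobject of $\cM$ which comes from an overconvergent $F$-isocrystal is a direct summand. \cite{Ke}, \cite[proof of Thm.~5.1.6]{DA}
\item[(c)] Every nonzero subobject of $\cM$ is contained in a subobject as in (b) with the same minimal slope. \cite[Thm.~1.2.2]{DA}
\end{itemize}
\end{prop}

\section{Proof of the Main Theorem}
Let $X$ be as in Theorem 1, and let $A$ be the universal family over an alteration $S$ of $X$. Let $\Omega$ be an algebraic closure of $k(S)$, and put $m=g-f$. By Corollary \ref{anumber}, $A_\Omega$ has $a$-number at most $1$. We exclude in turn the cases $1\le f\le g-3$, $f=g-1$ and $f=g$.

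\subsection{The case $1\le f\le g-3$}
Here $g\ge4$ and $m\ge3$. Let $G_+$ and $G_-$ be the simple $p$-divisible groups of height $m$ and dimensions $m-1$ and $1$. Put
$$G_>=\mu_{p^\infty}^f\times G_+,\qquad G_<=G_-\times(\Q_p/\Z_p)^f,\qquad N=g(g+1)/2 .$$
Let $C_f\subset\A_g$ be the locus where the $p$-divisible group is $G_>\times G_<$. We define $C_0$ in the same way, with $m=g$. The locus $C_f$ is a smooth central leaf. On it the slope filtration presents the universal $p$-divisible group as an extension of a form $\mathcal G_<$ of $G_<$ by a form $\mathcal G_>$ of $G_>$ \cite{O2}.

\begin{prop}\label{chai}
(Chai) Let $x\in C_f(k)$. The locus in the formal completion of $C_f$ at $x$ where $\mathcal G_>$ and $\mathcal G_<$ are constant is a $p$-divisible formal group $\cH$ under Baer sum. Its isocrystal is the space of symmetric linear maps from the isocrystal of $G_<$ to that of $G_>$. In particular $\cH$ has height $N$ and dimension $d-1$, and $\dim C_0=d-1$. \cite{Ch}; see also \cite[\S4.1]{CS}, \cite{DvH}.
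\end{prop}

Dividing by $\mathcal G_>[p]$ defines a finite radicial surjection $\Pi:C_f\to C_f$, defined over a finite field. It keeps $\mathcal G_>$ and $\mathcal G_<$ and multiplies the extension class by $p$. So the fiber of $\Pi^r$ through $x$ is $\cH[p^r]$, and $\deg\Pi=p^N$.

\medskip
\emph{Step 1. Two constants.}
For $A'$ in $C_f$ or $C_0$, let $\alpha_\pm$ be the copy of $\alpha_p$ in $G_\pm$. The line $\Lie\alpha_+$ lies in the image of the $p$-th power map, so it is in the right kernel of $\beta$. Since $G_-$ is isotropic, $\Lie\alpha_-$ is in the left kernel. These lines give flags of types $R$ and $L$.

The closure of $C_0$ is complete, so for each type there is an example with $\lambda^{d-1}>0$. By Lemma \ref{LR} there are constants $\nu_L,\nu_R$ such that
\begin{equation}\label{nu}
(\lambda+(p-1)w)^{d-1}=\nu_L\lambda^{d-1},\quad\text{respectively}\quad\nu_R\lambda^{d-1},
\end{equation}
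for every flag of type $L$, respectively $R$, over a base of dimension $d-1$.

Both $A'^{(p)}/\alpha_+$ and $\Pi(A')/\alpha_-$ are the quotient of $A'$ by $G_>[p]\times G_-[F]$. So for a family $A'$ over a base of dimension $d-1$ which is generically in $C_f$ or $C_0$,
\begin{equation}\label{pi}
p^{d-1}\nu_R\,\lambda(A')^{d-1}=\nu_L\,\lambda(\Pi A')^{d-1}.
\end{equation}
Summing over the components of $C_0$ and using $\deg\Pi=p^N$, we get $p^{d-1}\nu_R=p^N\nu_L$, that is, $\nu_R=p^{g+1}\nu_L$.

\medskip
\emph{Step 2. There is a subvariety $Y\subset C_f$ of dimension $d-1$ with complete closure.}
The variety $A_\Omega$ contains a unique $\alpha_p$. Its Lie algebra lies in the image of the $p$-th power map, so $\beta$ vanishes on it. Put $B=A_\Omega/\alpha_p$. In terms of Dieudonn\'e modules, the vanishing of $\beta$ says that $F$ and $V$ kill the kernel $K$ of $B^t\to A_\Omega\to B$. So $K\cong\alpha_p^2$.

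As in \cite{MB}, the subgroups $\alpha_t\subset K$ of order $p$ give principally polarized varieties $A_t=B^t/\alpha_t$ for $t\in\P^1_\Omega$, and $A_\Omega$ is one of them. On $\P^1$ the bundle $\fw=\Lie(K/\alpha_t)$ has degree $1$, and the quotient of $A_t$ by $K/\alpha_t$ is the constant variety $B$. So $\deg w=-1$, $\deg\lambda=p-1$ and $\deg\Delta=p^2+1$. Hence some $A_t$ has $a$-number at least $2$.

For this $A_t$, the isotropic line $\fw$ belongs to a flag of type $L$ or $R$. If $a\ge3$, take $\fq$ inside the kernel of $\beta(\fw,\cdot)$. If $a=2$, then $\beta$ is degenerate because $m\ge3$. So it has rank at most $1$, and $\fw$ lies in one of its two kernels.

The variety $A_\Omega$ is determined by the polarized variety $B^t$ and a point of $\P^1$, so $B^t$ depends on at least $d-1$ moduli. Spread out $A_t$ and restrict it to a general hypersurface. We get a family $A'$ of generic $p$-rank $f$ over a base of dimension $d-1$, with $(\lambda(A')+(p-1)w)^{d-1}>0$. By \eqref{nu}, $\lambda(A')^{d-1}>0$ and one of $\nu_L,\nu_R$ is nonzero. Hence both are nonzero and they are distinct.

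By Corollary \ref{anumber}, the generic $a$-number of $A'$ is $2$. The two kernels of $\beta$ are nonzero. They have no common line, by \eqref{nu} and $\nu_L\ne\nu_R$.

We now apply Kraft's classification by primitive cyclic words \cite{Kr} to the local-local part of $A'[p]$ at the geometric generic point. A word $F^iV^jF^{i'}V^{j'}$ is self-dual only if its four exponents are equal, and then it is not primitive. So there are two words, each of the form $F^iV^j$. The $\alpha_p$ in such a summand lies in the right kernel if and only if $i\ge2$, and in the left kernel if and only if $j\ge2$. Hence the words are $F^{m-1}V$ and $FV^{m-1}$, and $A'[p]\cong(G_>\times G_<)[p]$. The group $G_>\times G_<$ is minimal, so it is determined by its $p$-torsion \cite{O3}. Thus $A'$ is generically in $C_f$. Let $Y$ be the intersection of its image with $C_f$.

\medskip
\emph{Step 3. $Y$ is periodic.}
Let $Y_j$ be the reduced inverse image of $Y$ under $\Pi^j$. Its generic point is isogenous to that of $Y$, so its closure is complete. Let $\deg Y_j$ be the $\lambda$-degree of this closure. By \eqref{pi},
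$$p^N\deg Y_{j+1}=\deg(\Pi|_{Y_{j+1}})\cdot\deg Y_j\le p^N\deg Y_j .$$
The $Y_j$ are defined over one finite field and have bounded degree, so they are finite in number. As $\Pi$ is bijective, $\Pi^r(Y)=Y$ for some $r>0$. The displayed equality then shows that $\Pi^r|_Y$ has degree $p^{Nr}$.

Let $x$ be a smooth point of $Y$. For every $j$, the fiber of $\Pi^{rj}|_Y$ through $x$ has length at least $p^{Nrj}$, so it is all of $\cH[p^{rj}]$. Hence the completion $\widehat Y_x$ contains $\cH$. By dimension, $\widehat Y_x=\cH$.

\medskip
\emph{Step 4. The contradiction.}
Let $U$ be the smooth locus of $Y$, over a finite field. The splittings of the connected-\'etale sequence of $\mathcal G_<[p^j]$ form a finite radicial cover of $U$. By Step 3 it has a section over $\widehat{\mathcal O}_{Y,x}$, whose fraction field is separable over the function field of $U$. So it has a section over $U$. Therefore the connected part of $\mathcal G_<$ is a quotient of the $p$-divisible group over $U$, and $\cM$ has a nonzero subobject of slope $1/m$.

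Since $f\ge1$, the minimal slope of $\cM$ is $0$. By Proposition \ref{crys}, $\cM$ is decomposable, and the $p$-divisible group over $U$ has a nonscalar endomorphism. At $x$ this is a pair $(e_>,e_<)$ of endomorphisms of $G_>$ and $G_<$. It extends over $\cH$, so by Proposition \ref{chai} we have $e_>h=he_<$ for every symmetric $g\times g$ matrix $h$. Then $e_>$ and $e_<$ are the same scalar, a contradiction. This proves Theorem 1(a). \qed

\subsection{Limits of Hodge classes}
From now on $f\ge g-1$, and $\lambda$ means $\lambda(A)$ unless stated otherwise. The local-local part $G'$ of $A_\Omega[p^\infty]$ is zero or has height $2$. Let $T$ be the $p$-adic Tate module of $A(\Omega)$, and put $M_0=\Hom(T,\Z_p)$ and $W=M_0\otimes\Q_p$. The polarization identifies $M_0$ with $\Hom(\mu_{p^\infty},A_\Omega[p^\infty])$.

For lattices $M,M'\subset W^r$, let $A(M,M')$ be the variety $p$-power isogenous to $A_\Omega^r$ with the following $p$-divisible group. Its multiplicative part has cocharacter lattice $M$, its Tate module is dual to $M'$, and its local-local part is $G'^r$. The dual variety is $A(M',M)$, and $A(M,M)$ is principally polarized. Write $\lambda(M,M')$ for the Hodge class. By Lemma \ref{isog} it is symmetric and increasing in $M$ and $M'$, and
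\begin{equation}\label{sub}
\lambda(M_1+M_2,M')\le\lambda(M_1,M')+\lambda(M_2,M').
\end{equation}
Twisting by Frobenius gives
\begin{equation}\label{hom}
\lambda(p^{-1}M,p^{-1}M')=p^2\lambda(M,M'),\qquad
\lambda(M,p^{-j}M')=p^j\lambda\big(A(M,M')/G'^r[F^j]\big).
\end{equation}

\begin{defn}
For $a,b\in W^r$, the \emph{limit class} $\Lambda(a,b)$ is the sequence of nef classes
$$p^{-2j}\lambda(M+\Z_pp^{-j}a,\ M'+\Z_pp^{-j}b),\qquad j\ge0 .$$
\end{defn}

By \eqref{hom} the sequence is decreasing. So products of $d$ factors, each a limit class or $\lambda$, are defined by passing to the limit. Again by \eqref{hom}, each of the sequences given by two choices of $(M,M')$ is bounded by a shift of the other. So these products do not depend on $(M,M')$. The class $\Lambda(a,b)$ is symmetric and subadditive in each variable, it is bounded by a multiple of $\lambda$, and $\Lambda(a,0)\le\Lambda(a,b)$. For a basis $\ell_i$ of $M_0$, \eqref{sub} and \eqref{hom} give
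\begin{equation}\label{big}
\lambda\le\textstyle\sum_{i,j}\Lambda(\ell_i,\ell_j).
\end{equation}

\begin{defn}
For a set $\Sigma$ of limit classes, $\rk\Sigma$ is the largest $s$ such that $D_1\cdots D_s\lambda^{d-s}>0$ for some $D_i\in\Sigma$, not necessarily distinct.
\end{defn}

\begin{prop}
(Br\"and\'en--Huh) $\rk(\Sigma\cup\Sigma')+\rk(\Sigma\cap\Sigma')\le\rk\Sigma+\rk\Sigma'$.
\end{prop}

Indeed, volume polynomials of nef classes are Lorentzian in any characteristic, and so are their limits. The support of a Lorentzian polynomial is the set of bases of a polymatroid \cite[Thms.~2.25, 4.6]{BH}.

\begin{lem}\label{rank}
\begin{itemize}
\item[(a)] If $f=g$, every $\Lambda(a,b)$ has rank at most $1$. For $\ell\in W$, the set $\{\Lambda(\ell,\ell'):\ell'\in W\}$ has rank at most $g-1$.
\item[(b)] Let $f=g-1$, and suppose that the subgroup $\alpha_p$ of $A(M,M)$ has class $w=0$ for every lattice $M\subset W$. Then every $\Lambda(\ell,\ell)$ has rank at most $1$.
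\end{itemize}
\end{lem}
\begin{proof}
In (b) put $a=b=\ell$. In (a) the class is zero if $a$ or $b$ is zero, so we assume that both are nonzero. Choose $M$ in which $a$ is primitive. Put $M_j=M+\Z_pp^{-j}a$, define $M'_j$ likewise from $b$, and let $B_j=A(M_j,M'_j)$.

Choose lattices $M_1=M^1\subset\dots\subset M^{rf}=p^{-1}M$, each of index $p$ in the next. The lattices $M^i+\Z_pp^{-j-1}a$ filter the multiplicative part of $B_j[F]$, and the classes $z_1,\dots,z_{rf}$ of the graded pieces are Chern roots of $E_{B_j}$. In (b) there is one more root, $-pw=0$. For $i\ge2$,
$$(p-1)z_i=\lambda(M^i+\Z_pp^{-j-1}a,M'_j)-\lambda(M^{i-1}+\Z_pp^{-j-1}a,M'_j).$$
After division by $p^{2j}$, both terms represent $\Lambda(p^{-1}a,b)$. So $p^{-4j}c_2(E_{B_j})\lambda^{d-2}\to0$, and the same holds for $B_j^t$. Since $\lambda(B_j)^2=c_2(E_{B_j})+c_2(E_{B_j^t})$, we get $\Lambda(a,b)^2\lambda^{d-2}=0$.

For the second assertion of (a), take $a=\ell$ and $B_j=A(M_j,M_0)$. As $G'=0$, the sequence $p^{-j}\lambda(B_j)$ is decreasing. Its limit $D$ is independent of $M$, and $\Lambda(\ell,\ell')\le D$ for $\ell'\in M_0$. As before $p^{-j}z_i\to0$ for $i\ge2$, so $p^{-j}z_1\to D$. The class $c_g(E_{B_j^t})$ is the complete symmetric polynomial of degree $g$ in the $z_i$, and it vanishes. Hence $D^g\lambda^{d-g}=0$.
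\end{proof}

\begin{lem}\label{norm}
Let $\Gamma$ be a product of $d-1$ factors, each a limit class or $\lambda$. Suppose $\Lambda(\ell,0)\Gamma=0$ for all $\ell\in W$, which is automatic if $f=g$.
\begin{itemize}
\item[(a)] $\lambda(M,p^{-1}M')\Gamma=p\,\lambda(M,M')\Gamma$ for all lattices $M,M'\subset W^r$.
\item[(b)] There is a seminorm on $\Sym^2W$ such that $\Lambda(a,b)\Gamma=\|\sum a_ib_i\|$. It is nonzero if $\lambda\Gamma>0$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Put $h_j=p^{-j}\lambda(M,p^{-j}M')\Gamma$. Frobenius maps $G'^r[F^{j+1}]/G'^r[F^j]$ to the twist of $G'^r[F^j]/G'^r[F^{j-1}]$, and this is generically an isomorphism. By \eqref{hom} and Lemma \ref{isog}(b), $h_{j+1}-h_j\ge p(h_j-h_{j-1})$. On the other hand $h_j=o(p^j)$, by \eqref{sub} and the hypothesis. Hence $h_1\le h_0$. The same holds with the two lattices exchanged, so the first formula of \eqref{hom} forces equality.

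(b) By (a), $\Lambda(a,b)\Gamma$ is a seminorm in each of $a$ and $b$. By the hypothesis, it does not change when we append a pair $(a_{r+1},b_{r+1})$ with one entry zero. It is also invariant under
$$a_i\mapsto a_i+ca_j,\qquad b_j\mapsto b_j-cb_i\qquad(i\neq j).$$
For $c\in\Z$ this substitution comes from an automorphism of $A^r$, and the case $c\in\Z_p$ follows by continuity.

Fix a basis $\ell_j$ of $W$, and scale it by a power of $p$ so that its $\Z_p$-span contains the $a_i$. Append the pairs $(\ell_j,0)$, use the substitutions to make every $a_i$ zero, and drop those pairs. We arrive at the pairs $(\ell_j,\tau_j)$, where $\sum a_i\otimes b_i=\sum\ell_j\otimes\tau_j$. The scaling does not affect the resulting value. So $\Lambda(a,b)\Gamma$ is a seminorm of the tensor $\sum a_i\otimes b_i$.

It remains to show that it vanishes for $a=(\ell,\ell')$ and $b=(\ell',-\ell)$. Put
$$B_{i,j}=A(M_0^2+\Z_pp^{-i}a,\ M_0^2+\Z_pp^{-j}b).$$
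The product polarization composed with $(x,y)\mapsto(y,-x)$ is an antisymmetric isomorphism from $A^2$ to its dual, and it identifies $B_{i,j}^t$ with $B_{j,i}$. For large $j$, the kernel $K$ of the antisymmetric isogeny $B_{j,j+1}\to B_{j+1,j}$ is generically $\mu_p\times\Z/p$. Let $H_1,H_2\subset K$ be the closures of the two factors.

The Dieudonn\'e bundle of $K$ has rank $2$ and a perfect symmetric pairing, and $H_1,H_2$ give isotropic lines in it. As $p$ is odd, the isotropic lines form an \'etale double cover of the base. So $H_1$ and $H_2$ are distinct in every fiber, and $H_1\cong K/H_2$. Therefore
$$\lambda(B_{j+1,j+1})-\lambda(B_{j,j+1})=\lambda(B_{j+1,j})-\lambda(B_{j,j}).$$
Dividing by $p^{2j}$ and using (a), we get $(p^2-2p+1)\Lambda(a,b)\Gamma=0$. The last assertion follows from \eqref{big}.
\end{proof}

Both remaining cases end with the following lemma. By $K_0$ we denote the function field of a model of $S$ over a sufficiently large finite field.

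\begin{lem}\label{end}
Let $x\in S(k)$ be a point of $p$-rank $f$ at which the moduli map is quasi-finite. Suppose that $A_x[p^\infty]=G_1\times G_2$ is an orthogonal decomposition with $G_1$ of height $2$ and $G_2$ ordinary. Suppose that over $\widehat S_x$ the decomposition persists and $G_1$ is constant. Then $\End(A_{K_0}[p^\infty])=\Z_p$.
\end{lem}
\begin{proof}
The polarized deformation space $\Def(G_2)$ has dimension $d$, so $\widehat S_x$ dominates it. By Serre--Tate theory, over $\widehat S_x$ we have $\End(G_2)=\Z_p$ and $\Hom(\Q_p/\Z_p,G_2)=\Hom(G_2,\mu_{p^\infty})=0$. So every endomorphism of $A$ has an eigenvalue of multiplicity at least $2g-2$. Since $2g-2>g$, this eigenvalue is rational.

If the lemma fails, $A$ has a nonscalar semisimple endomorphism by Proposition \ref{crys}(a). Subtracting that eigenvalue, we see that $A_\Omega$ is isogenous to the product of an elliptic curve and a principally polarized variety $A'$ of dimension $n$. Since $S$ is complete, both factors have potentially good reduction at every valuation. So the elliptic curve is constant. A variety of $p$-rank at least $g-1$ has only finitely many subgroup schemes of each order, so $A'$ depends on $d=\dim\A_n$ moduli. But the generic point of $\A_n$ does not have potentially good reduction at a valuation centered on the boundary.
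\end{proof}

\subsection{The case $f=g-1$}
\emph{Step 1. The subgroup $\alpha_p\subset A$ has class $w=0$.}
Let $\fw$ be its Lie algebra. Since $m=1$, the form $\beta$ on $\fw$ is a nonzero section of a line bundle of class $(p+1)w$. So $w\ge0$. The class $\Delta$ of \eqref{delta} is represented by an effective divisor, supported on the locus $a\ge2$.

Suppose $w\ne0$. Then Corollary \ref{gap} forces $w\lambda^{d-1}=\kappa\lambda^d$, and Lemma \ref{unique}(b) gives
$$\Delta\lambda^{d-1}=\Delta^2\lambda^{d-2}=0,\qquad\Delta^3\lambda^{d-3}\ne0 .$$
A nonzero effective exceptional divisor on a surface has negative square. Applying this to general surface sections of $X$, we see that $Z=X\cap\{a\ge2\}$ has codimension at least $3$ in $X$. The last inequality shows that $Z$ has a component of codimension exactly $3$. Let $\mathcal O$ be the local ring of $X$ at the generic point of this component. By Corollary \ref{anumber}, the $a$-number there is $2$ or $3$.

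Over $\mathcal O$, the relative position of the Lagrangian subbundles $E_A$ and $F^*\Lie A$ is described by a symmetric $a\times a$ matrix, whose corank at each point is the $a$-number. Its determinant is zero, and its minors of size $a-1$ generate an ideal primary to the maximal ideal. If $a=2$, the two diagonal entries already generate such an ideal. This contradicts $\dim\mathcal O=3$.

If $a=3$, then $\mathcal O$ is an algebra over the coordinate ring $R_0$ of singular symmetric $3\times3$ matrices. Let $I\subset R_0$ be the ideal of $2\times2$ minors. The ring $R_0$ is the ring of $O_2$-invariants in the coordinate ring $R_1$ of $2\times3$ matrices \cite{DP}. It is a direct summand of $R_1$ because $p$ is odd. The radical of $IR_1$ defines the matrices of rank at most $1$, a Cohen--Macaulay variety of codimension $2$. By Peskine and Szpiro \cite[III.4.1]{PS}, this implies $H^i_I(R_1)=0$ for $i>2$. So $H^i_I$ vanishes for $i>2$ on $R_0$, and hence on all $R_0$-modules. But $H^3_I(\mathcal O)\ne0$ by Grothendieck's nonvanishing theorem.

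Thus $w=0$. The argument applies to every $A(M,M)$ with $M\subset W$, so Lemma \ref{rank}(b) is available.

\medskip
\emph{Step 2. The class $w_j$ of $G'[F^{j+1}]/G'[F^j]$ is zero for all $j$.}
The $\ell$ with $\Lambda(\ell,0)\lambda^{d-1}=0$ form a subspace $W_0\subset W$. Suppose $W_0\ne W$. Each $\Lambda(\ell,0)\le\Lambda(\ell,\ell)$ has rank at most $1$. By subadditivity, $\Sigma=\{\Lambda(\ell,0):\ell\in W\}$ has rank $s\le g-1<d$. Choose $\Gamma=D_1\cdots D_s\lambda^{d-1-s}$ with $D_i\in\Sigma$ and $\lambda\Gamma>0$. Then Lemma \ref{norm} applies to $\Gamma$.

For $\ell\notin W_0$, the sets $\{\Lambda(\ell,0)\}$ and $\{\Lambda(\ell,0),\Lambda(\ell,\ell)\}$ both have rank $1$. By submodularity, adding $\Lambda(\ell,\ell)$ to $\Sigma$ does not raise the rank. So $\|\ell^2\|=0$. These squares span $\Sym^2W$, which contradicts Lemma \ref{norm}(b).

Hence $W_0=W$. Lemma \ref{norm}(a) for $\Gamma=\lambda^{d-1}$, together with \eqref{hom}, gives $w_j\lambda^{d-1}=0$ for all $j$. Suppose $w_0=\dots=w_{j-1}=0$. Then $A/G'[F^j]$ is balanced with Hodge class $\lambda$, and $w_j\ge pw_{j-1}=0$. So $w_j=0$ by Corollary \ref{gap}.

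\medskip
\emph{Step 3. Descent of $G'$.}
Since $\beta$ vanishes nowhere on $\fw$, we have $E_A=F^*\fw\oplus E_1$ with $E_1=\fw^\perp$. Dually $\Lie A=\fw\oplus E_1^\vee$. The Verschiebung is generically bijective on $E_1$. After an alteration, $E_1$ is generically spanned by $V$-stable line subbundles $L_1,\dots,L_n$. Their classes $x_i$ satisfy $x_i\ge0$.

We claim that $x_i\lambda^{d-1}>0$. The bundle $L_i$ defines a quotient of $A[F]$ of order $p$, whose Cartier dual is a subgroup of $A^{(p)}$ of class $-x_i$. Also $\lambda_n=x_i\,c_{n-1}(E_1/L_i)$, and the second factor is a polynomial in $x_i$ and the $\lambda_j$. If $x_i\lambda^{d-1}=0$, Lemma \ref{unique}(a) gives $\lambda_n\lambda^{d-n}=0$, which is false.

Now fix $S$, and measure degrees by $\lambda^{d-1}$. Choose $s$ so that each $p^s\deg L_i$ exceeds the degree of every rank one subsheaf of $\Omega^1_S$. We show by induction on $j$ that the subgroup $G'[F^j]$ of $A^{(p^s)}$ is defined over $k(S)$.

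If this holds for $j$, the quotient $B$ is an abelian scheme outside a subset of codimension $2$ in $S$. Let $\fw_j\subset\Lie B$ be the Lie algebra of its $\alpha_p$, which is defined on an alteration. The map $\fw_j\oplus F^{s*}E_1^\vee\to\Lie B$ is generically an isomorphism. By Step 2 both sides have the same first Chern class, so it is an isomorphism. Hence outside codimension $2$ in $S$,
$$F^*\Lie B=\cK\oplus F^{(s+1)*}E_1^\vee,$$
where $\cK$ is the kernel of the $p$-th power map and $\deg\cK=0$.

The canonical connection induces an $\mathcal O_S$-linear map $\cK\to F^{(s+1)*}E_1^\vee\otimes\Omega^1_S$. If it were nonzero, some $\cK\otimes L_i^{p^{s+1}}$ would embed in $\Omega^1_S$, contrary to the choice of $s$. So $\cK$ is horizontal. By Cartier descent $\fw_j$ is defined over $k(S)$, which completes the induction.

Thus the local-local part of $A^{(p^s)}[p^\infty]$ is a $p$-divisible subgroup over $k(S)$. Being canonical, it is defined over $K_0$. The polarization is perfect on it, so it is an orthogonal direct summand. This decomposition extends over a dense open subset of $S$. Over the completion at a closed point of that subset, the supersingular summand of height $2$ is constant. This contradicts Lemma \ref{end} for the family $A^{(p^s)}$. \qed

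\subsection{The case $f=g$}
For a subspace $\fm\subset\Sym^2W$, let $\rk\fm$ be the rank of the set of all $\Lambda(a,b)$ with $\sum a_ib_i\in\fm$. By Lemma \ref{norm}, it can be computed from any spanning set of $\fm$. Put $\nul\fm=\dim\fm-\rk\fm$. By Lemma \ref{rank}(a) and submodularity, $\nul$ is nondecreasing and
\begin{equation}\label{super}
\nul(\fm+\fm')+\nul(\fm\cap\fm')\ge\nul\fm+\nul\fm'.
\end{equation}
Moreover $\nul(\Sym^2W)=g$ by \eqref{big}, and $\nul(\ell W)\ge1$ for $\ell\ne0$ by Lemma \ref{rank}(a).

Call a nonzero vector $v\in T$ \emph{good} if the hyperplane $U=v^\perp\subset W$ satisfies $\rk(\Sym^2U)=d$, and \emph{bad} otherwise.

\medskip
\emph{Step 1. If $v$ is bad, then $\nul(\Sym^2U)\ge g-1$.}
First, $\nul(\ell U)\ge1$ for every nonzero $\ell\in U$. Otherwise $\rk(\ell U)=g-1$. Seminorms are continuous, so $\rk(\ell'U)=g-1=\rk(\ell'W)$ for all $\ell'\in W$ near $\ell$. Among these $\ell'$ there is a basis of $U$, so submodularity gives $\rk(UW)=\rk(\Sym^2U)$. There is also such an $\ell'\notin U$. Since $\ell'U\subset UW$ and $UW+\ell'W=\Sym^2W$, we get $\rk(UW)=d$. So $v$ is good, a contradiction.

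Now we prove $\nul(LU)\ge\dim L$ for subspaces $L\subset U$, by induction on $\dim L$. Take $0\ne\ell\in L$. By \eqref{super}, the hyperplanes $U'\subset U$ with $\nul(\ell U')=\nul(\ell U)$ have a common nonzero vector. So there is a hyperplane $U'$ with $\ell\notin U'$ and $\nul(\ell U')<\nul(\ell U)$. Put $L'=L\cap U'$. Then $L'U\cap\ell U=\ell L'\subset\ell U'$, and \eqref{super} gives $\nul(LU)\ge\nul(L'U)+1$. The case $L=U$ is the assertion.

\medskip
\emph{Step 2. The bad vectors do not span $T\otimes\Q_p$.}
Suppose $v_1,\dots,v_g$ is a basis of bad vectors, with dual basis $\ell_1,\dots,\ell_g$. By \eqref{super}, $g-\nul$ is subadditive under intersections. Intersecting the spaces $\Sym^2(v_j^\perp)$ for $j\ne i$ and using Step 1, we find $\rk(\Q_p\ell_i^2)=0$. So the span $\fm$ of the $\ell_i^2$ has $\nul\fm=g$. Then \eqref{super} gives $\nul(\fm\cap\ell W)\ge1$ for every $\ell\ne0$. But $\fm\cap\ell W=0$ for $\ell=\sum\ell_i$, because $g\ge3$.

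\medskip
\emph{Step 3. A good vector has nonzero specialization at every valuation of $\Omega$.}
We may assume that $v$ is primitive. Put $M^{(j)}=(M_0\cap U)+p^jM_0$ and $A_j=A(M^{(j)},M^{(j)})$. The Tate module of $A_j$ is $T+\Z_pp^{-j}v$. The classes $\lambda(A_j)$ decrease, and $\lambda(A_j)\ge\Lambda(\ell,\ell')$ for $\ell,\ell'\in M_0\cap U$. Since $v$ is good, $\lambda(A_j)^d$ converges to a positive number.

Let $H\subset A_{j+1}$ be the generically multiplicative subgroup of order $p$ with quotient $A(M^{(j)},M^{(j+1)})$. Then $0\le(p-1)z(H)\le\lambda(A_j)-\lambda(A_{j+1})$, so
$$(p-1)\,z(H)\,\lambda(A_{j+1})^{d-1}\le\lambda(A_j)^d-\lambda(A_{j+1})^d\longrightarrow0 .$$
By Corollary \ref{gap}, $z(H)=0$ for large $j$, and $H$ is multiplicative everywhere. Its Cartier dual is an \'etale quotient of $A_{j+1}[p]$, in which the image of $p^{-j-1}v$ is nonzero. So $v$ does not specialize to zero.

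\medskip
\emph{Step 4. The contradiction.}
Let $T_1\subset T$ be the saturated submodule generated by the kernels of specialization at all valuations of $\Omega$ which lie over divisors of $S$. By Steps 2 and 3, $T_1\ne T$. The Galois group of $K_0$ acts on $T/T_1$, and the action is unramified along every divisor. By purity, $T/T_1$ is a lisse sheaf on the projective model of $S$.

Hence, on the ordinary locus, the corresponding unit-root subobject of $\cM$ comes from an overconvergent $F$-isocrystal. By Proposition \ref{crys}, $(T/T_1)\otimes\Q_p/\Z_p$ is a direct summand of $A[p^\infty]$ up to isogeny. In particular $\End(A_{K_0}[p^\infty])\ne\Z_p$.

At a general closed point $x$, the Serre--Tate pairing on $\widehat S_x$ therefore satisfies $q(v,\cdot)=1$ for some primitive vector $v$. A complement to $v$ in the Tate module gives an orthogonal decomposition $A_x[p^\infty]=G_1\times G_2$ with $G_1$ of height $2$. The condition $q(v,\cdot)=1$ says that this decomposition persists over $\widehat S_x$ with $G_1$ constant. This contradicts Lemma \ref{end}, and Theorem 1(b) is proved. \qed

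\begin{rem}
For $f=g-2$, the construction in Step 2 of Section 3.1 still produces a variety of $a$-number $2$. But the form $\beta$ is then nondegenerate. None of its $p+1$ isotropic lines lies in a kernel, so Lemma \ref{LR} does not apply, and there is no canonical morphism $\Pi$. For odd $p$, this is the only case of the uniqueness question of Keel and Sadun that Theorem 1 leaves undecided.
\end{rem}

\begin{thebibliography}{GMST}
\bibitem[BH]{BH} P.~Br\"and\'en and J.~Huh, Lorentzian polynomials, Ann. of Math. 192 (2020).
\bibitem[CS]{CS} A.~Caraiani and P.~Scholze, On the generic part of the cohomology of compact unitary Shimura varieties, Ann. of Math. 186 (2017).
\bibitem[Ch]{Ch} C.-L.~Chai, Hecke orbits on Siegel modular varieties, in Geometric Methods in Algebra and Number Theory, Progr. Math. 235 (2005).
\bibitem[DA]{DA} M.~D'Addezio, Parabolicity conjecture of $F$-isocrystals, Ann. of Math. 198 (2023); arXiv:2012.12879.
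\bibitem[DvH]{DvH} M.~D'Addezio and P.~van Hoften, Hecke orbits on Shimura varieties of Hodge type, arXiv:2205.10344.
\bibitem[DP]{DP} C.~De Concini and C.~Procesi, A characteristic free approach to invariant theory, Adv. Math. 21 (1976).
\bibitem[dJ]{dJ} A.~J.~de Jong, Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic, Invent. Math. 134 (1998).
\bibitem[EvG]{EvG} T.~Ekedahl and G.~van der Geer, Cycle classes of the E-O stratification on the moduli of abelian varieties, in Algebra, Arithmetic, and Geometry I, Progr. Math. 269 (2009).
\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, Degeneration of Abelian Varieties, Springer, 1990.
\bibitem[vdG]{vdG} G.~van der Geer, Cycles on the moduli space of abelian varieties, in Moduli of Curves and Abelian Varieties, Vieweg, 1999.
\bibitem[GMST]{GMST} S.~Grushevsky, G.~Mondello, R.~Salvati Manni and J.~Tsimerman, Compact subvarieties of the moduli space of complex abelian varieties, arXiv:2404.06009.
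\bibitem[Ja]{Ja} J.~Jang, Generic ordinarity for semi-stable fibrations, arXiv preprint, 2008.
\bibitem[Ke]{Ke} K.~Kedlaya, Full faithfulness for overconvergent $F$-isocrystals, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.
\bibitem[KS]{KS} S.~Keel and L.~Sadun, Oort's conjecture for $A_g\otimes\C$, J. Amer. Math. Soc. 16 (2003).
\bibitem[Kr]{Kr} H.~Kraft, Kommutative algebraische $p$-Gruppen, manuscript, Bonn, 1975; see also F.~Oort, A stratification of a moduli space of abelian varieties, Progr. Math. 195 (2001).
\bibitem[MB]{MB} L.~Moret-Bailly, Familles de courbes et de vari\'et\'es ab\'eliennes sur $\P^1$, Ast\'erisque 86 (1981).
\bibitem[O1]{O1} F.~Oort, Subvarieties of moduli spaces, Invent. Math. 24 (1974).
\bibitem[O2]{O2} F.~Oort, Foliations in moduli spaces of abelian varieties, J. Amer. Math. Soc. 17 (2004).
\bibitem[O3]{O3} F.~Oort, Minimal $p$-divisible groups, Ann. of Math. 161 (2005).
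\bibitem[PS]{PS} C.~Peskine and L.~Szpiro, Dimension projective finie et cohomologie locale, Publ. Math. IH\'ES 42 (1973).
\bibitem[Ro]{Ro} D.~R\"ossler, On the group of purely inseparable points of an abelian variety defined over a function field of positive characteristic, Comment. Math. Helv. 90 (2015).
\bibitem[TO]{TO} J.~Tate and F.~Oort, Group schemes of prime order, Ann. Sci. \'Ecole Norm. Sup. 3 (1970).
\bibitem[Yu]{Yu} X.~Yuan, Positivity of Hodge bundles of abelian varieties over some function fields, Compos. Math. 157 (2021).
\end{thebibliography}

\end{document}
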